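\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{\mathrm{ul}}
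\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Soliton resolution for generic Galilean invariant Schr\"odinger equations in the non-radial case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the translation invariant equation
$i\partial_t\psi+\Delta\psi=(W*|\psi|^2+f(|\psi|^2))\psi$ on $\R^n$, for data of any size and with no symmetry. For $n=3,4,5$ and a Baire generic pair $(W,f)$, we prove that every $H^1$-bounded solution without radiation is a single travelling solitary wave. It follows that every $H^1$-bounded solution resolves, as $t\to\infty$, into a free wave and finitely many decoupled travelling solitary waves, whose parameters may depend on time. The error tends to zero in $H^1$ when $n=5$, and in $L^p$, $2<p<2n/(n-2)$, when $n=3,4$. The $H^1$ result extends to $n\ge6$ under an a priori H\"older bound. For generic saturated nonlinearities with $n\le 5$, this describes all finite energy solutions. In particular, generic equations have no breathers, and all their multi-soliton collisions are inelastic.
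\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
The soliton resolution conjecture predicts that a bounded solution of a nonlinear Schr\"odinger equation breaks up into radiation and moving solitary waves. It has two parts. One must separate the radiation from a bound part, and one must identify the bound part.

The first part has been carried out in high dimensions by Tao \cite{T2007} and, for general localized interactions and radial data, by Soffer and Wu \cite{SW}. The second part is a rigidity problem: a solution which never radiates should be a solitary wave. This fails for some equations, as the breathers of the one-dimensional cubic equation show. The last section of \cite{SW} argues that such coherent structures should be non-generic. It proposes to prove first that the bound part is almost periodic in time, and then to remove it by resonance theory. Komech has conjectured, for a general symmetry group, that solitary waves are the only asymptotic states of a generic invariant equation; see \cite{CKK}.

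This paper proves generic rigidity for the standard class of Galilean invariant equations, those with a local and a Hartree nonlinearity \cite{Caz}. There is no external potential and no symmetry of the data, so any number of solitons may move and collide. The proof does not pass through almost periodicity, and it makes no spectral assumption.

\subsection{Setting of the problem}
Let $n\ge3$ and $2^*=2n/(n-2)$. For a pair $g=(W,f)$ of real functions, consider
\begin{equation}\label{SE}
i\partial_t\psi+\Delta\psi=F_g(\psi):=\big(W*|\psi|^2+f(|\psi|^2)\big)\psi,\qquad (t,x)\in\R\times\R^n .
\end{equation}
Fix exponents $a>2/n$ and $0\le b<2/(n-2)$. Put $\varpi(s)=s^a$ for $s\le1$ and $\varpi(s)=s^b$ for $s\ge1$. Let $\mathcal F$ be the completion of $C_c^\infty((0,\infty);\R)$ for the seminorms
\[
\sup_{s>0}\ \varpi(s)^{-1}|(s\partial_s)^kf(s)|,\qquad k=0,1,2,\dots
\]
Its elements are mass-supercritical at zero and energy-subcritical at infinity. Let $\mathcal S_e$ be the space of real even Schwartz functions on $\R^n$. The space of equations is the Fr\'echet space
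\[
\cX:=\mathcal S_e\times\mathcal F .
\]
We study solutions which are uniformly bounded in
\[
\cH:=H^1(\R^n)\quad(n=3,4,5),\qquad \cH:=H^1(\R^n)\cap C^{1/2}(\R^n)\quad(n\ge6).
\]
A \emph{solitary wave} is a solution of the form
\begin{equation}\label{sol}
R(t,x)=e^{i(v\cdot x/2-|v|^2t/4+\omega t)}Q(x-vt),\qquad v\in\R^n,\quad\omega\in\R,\quad Q\in H^1(\R^n;\mathbb C).
\end{equation}

\begin{definition}
A function $z\in L^\infty(\R;L^2)$ is \emph{non-radiative} if $e^{-it\Delta}z(t)\to0$ weakly in $L^2$, both as $t\to+\infty$ and as $t\to-\infty$. We write $\cK_M(g)$ for the set of non-radiative solutions $U$ of \eqref{SE} with $\sup_t\|U(t)\|_{\cH}\le M$.
\end{definition}

This definition requires no compactness, decay or recurrence. It covers breathers and elastic multi-soliton collisions, if there are any.

\subsection{Statement of the result}
\begin{theorem}[Rigidity]\label{thm1}
There is a dense $G_\delta$ set $\cG\subset\cX$ such that, for every $g\in\cG$ and every $M$, each element of $\cK_M(g)$ is a solitary wave.
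\end{theorem}

Let $\|\cdot\|_*$ be the $H^1$ norm if $n\ge5$. If $n=3,4$, let it be the $L^p$ norm for any fixed $p\in(2,2^*)$.

\begin{theorem}[Soliton resolution]\label{thm2}
Let $g\in\cG$, and let $\psi$ solve \eqref{SE} on $[0,\infty)$ with $\sup_{t\ge0}\|\psi(t)\|_{\cH}\le M$. There are $\psi_+\in H^1$ and an integer $J_0\le C(g)M^2$ such that
\begin{equation}\label{goal}
\lim_{t\to\infty}\ \inf_{R_1,\dots,R_{J_0}}\Big\|\psi(t)-e^{it\Delta}\psi_+-\sum_{j=1}^{J_0}R_j(t)\Big\|_*=0,
\end{equation}
where the infimum is over solitary waves, the zero solution included.

More precisely, every sequence $t_k\to\infty$ has a subsequence for which there are $0\le J\le J_0$, nonzero solitary waves $R_1,\dots,R_J$, and points $x_{j,k}$ with $|x_{j,k}-x_{l,k}|\to\infty$ for $j\ne l$, such that
\begin{equation}\label{goal2}
\Big\|\psi(t_k)-e^{it_k\Delta}\psi_+-\sum_{j=1}^JR_j(0,\cdot-x_{j,k})\Big\|_*\to0 .
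\end{equation}
Moreover, $\psi(t_k+\cdot,x_{j,k}+\cdot)\to R_j$ in $C_{\rm loc}(\R;L^2_{\rm loc})$ for each $j$.
\end{theorem}

\begin{remark}
If $b<2/n$ and $n\le5$, Theorem \ref{thm2} applies to all initial data in $H^1$; see Example \ref{ex1}. For suitable $a,b$, any intercritical pure power equation is a limit of equations in $\cG$; see Example \ref{ex2}.
\end{remark}

\begin{remark}
Only the equation is generic. No initial data are excluded, and the solitary waves may be excited or unstable. On the other hand, the theorems do not decide any explicitly given equation. Nor do we prove that $J$ and the $R_j$ in \eqref{goal2} are independent of the sequence $t_k$.
\end{remark}

\subsection{Review of previous works and outline of the proof}
For intercritical local nonlinearities and $n\ge5$, Tao \cite{T2007} proved \eqref{goal2} with profiles in an attractor which is not identified. He observed that soliton resolution is essentially the assertion that this attractor consists of solitons. Theorem \ref{thm2} proves that assertion for generic equations \eqref{SE}.

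In the radial case, decompositions into a free wave and a weakly localized or localized part are due to Tao \cite{T2004}, Liu and Soffer \cite{LS}, and Soffer and Wu \cite{SW}. Without symmetry, Jia \cite{Jia} recently proved scattering outside finitely many thin cones for the focusing $\dot H^{1/2}$-critical power with $n\ge5$. Hassell, Jia and Wu \cite{HJW} obtained a conditional result of this type for $n=3$. None of these works shows that the bound part is made of solitary waves. For the dynamics of Hartree solitons, see \cite{FTY}.

The bound part has been identified for equations with special structure. Examples are integrable equations \cite{BJM}, the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO}, energy-critical wave equations \cite{DJKM,DKM}, and Klein--Gordon fields with a point nonlinearity \cite{KK}. Non-persistence of time-periodic solutions under perturbation is studied in \cite{Sig,Den,BMW}. We know of no earlier large data resolution into moving solitons for a non-integrable Schr\"odinger equation.

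\medskip
The {\bf proof of Theorem \ref{thm1}} has four steps. Write $\rho=|U|^2$.
\begin{enumerate}
\item Non-radiative solutions are smooth. For a generic equation, each of them persists under all small changes of the equation. It is therefore enough to destroy a given solution by a perturbation adapted to it.
\item Add to $f$ a very small, rapidly oscillating term. This ripples the solution along a level surface of $\rho$. Add to $W$ small peaks at $\pm y$. These produce translated copies of the ripple. Choose $y$ so that a copy touches the original at one point. If the width of the level set changes with time, the two ripples emit a high frequency wave from that point, and the smooth part of the solution cannot cancel it. So the width is constant.
\item Now copy a ripple from any other level onto an endpoint of this width. Unless the ripple moves together with the endpoint, the width oscillates. Hence $\rho$ moves by translation.
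\item A solution whose density moves by translation is a solitary wave.
\end{enumerate}

Several ingredients are borrowed. The weak wave operator and the double Duhamel argument are from \cite{T2004,T2007}. Applying the forward Duhamel formula to outgoing waves and the backward one to incoming waves goes back to Enss \cite{Enss} and is central in \cite{T2004,SW}. The persistence in Step 1 is the argument of Fort's theorem \cite{Fort}. The principle that rough coefficients must radiate is known in inverse scattering \cite{CV}, and nonlinear interactions are used to create point sources in \cite{KLU}.

\section{Preliminaries}
\subsection{Setup}
Let $\cL=i\partial_t+\Delta$. The $L^2$ product $\la\cdot,\cdot\ra$ is linear in its first argument. Put $\square_m=m+[0,1]^n$ for $m\in\mathbb Z^n$. The operators $P_{\le N}$, $P^t_{\le N}$ and $\Pi_N$ are smooth even Fourier cutoffs in space, in time and in space-time, respectively. Their symbols equal $1$ on the ball of radius $N$ and vanish outside the ball of radius $2N$. We set $P_{>N}=1-P_{\le N}$ and $P^t_{>N}=1-P^t_{\le N}$.

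We use the dispersive and Strichartz estimates \cite{KT}, and the following known facts.
\begin{itemize}
\item Local smoothing \cite{CS}: $\|P_{>N}e^{it\Delta}\phi\|_{L^2(\R\times\square_m)}\lesssim N^{-1/2}\|\phi\|_2$.
\item Local theory \cite[Chapter 4]{Caz}: an $H^1$-bounded solution of \eqref{SE} is continuous in $H^1$ and conserves mass and energy. It is bounded in $L^2(I;W^{1,2^*})$, uniformly over unit intervals $I$.
\item If $V\in L^{n/2}(\R^n)$ is real, then $-\Delta+V$ has no positive eigenvalue \cite{IJ,KoT}.
\end{itemize}

Put $p_0=\max\{1,2/(1+2a)\}$ and $\kappa_0=n(1/p_0-1/2)=\min\{n/2,na\}$. Then $\kappa_0>1$, and $\kappa_0>2$ if $n\ge5$. By the H\"older and Sobolev inequalities, on bounded subsets of $\cX\times H^1$,
\begin{equation}\label{Fbound}
F_g(\psi)\text{ is bounded in }H^{-1}\cap L^{p_0},\text{ and also in }W^{1,p_0}\text{ if }n\ge5 .
\end{equation}

Most of the work takes place in the smaller Fr\'echet space
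\[
\cX_0:=\mathcal S_e\times\{f\in\mathcal S(\R;\R):\ \supp f\subset[0,\infty)\},
\]
which embeds continuously and densely in $\cX$. Let $\|g\|_k$ be the Schwartz seminorm of $(W,f)$ with $k$ derivatives and weight of order $k$. For $g\in\cX_0$, the function $F^{\rm loc}(u)=f(|u|^2)u$ has bounded derivatives and vanishes to infinite order at $u=0$.

\begin{lemma}\label{cubes}
Let $\psi$ be a solution with $\|\psi(t)\|_{H^1}\le M$ on an interval $I$ of length $T$. Put $V=W*|\psi|^2$ and $\mu_m=\sup_{t\in I}\|\psi(t)\|_{L^2(\square_m)}$. Then $\sum_m\mu_m^2\lesssim(1+T)M^2$. Given $\eta>0$ and $p\in(2,2^*)$, there is a union $\cE$ of boundedly many cubes such that
\[
\|\psi(t)\|_{L^p(\cE^c)}+\|V(t)\|_{W^{1,\infty}(\cE^c)}\le\eta\qquad(t\in I).
\]
The number of cubes depends only on $\eta,p,T,M$ and one seminorm of $W$.
\end{lemma}
\begin{proof}
Test the identity
\begin{equation}\label{mass}
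\partial_t|\psi|^2=-2\nabla\cdot\im(\bar\psi\nabla\psi)
\end{equation}
against a cutoff around $\square_m$, integrate in time, and sum over $m$. This gives the first claim. It follows that $\sup_{I\times\square_m}(|V|+|\nabla V|)$ is summable in $m$. Let $\cE$ consist of the cubes on which this quantity or $\mu_m$ exceeds a small threshold. The $L^p$ bound follows from
$\|\psi\|_{L^p(\cE^c)}^p\lesssim M^2\sup_{\square_m\not\subset\cE}\|\psi\|_{L^p(\square_m)}^{p-2}$ and interpolation on each cube.
\end{proof}

\subsection{Wave operators}
Suppose that $z\in L^\infty(\R;L^2)$ and $\cL z\in L^\infty(\R;L^p)$ for some $p<2n/(n+2)$. Then $z$ is non-radiative if and only if
\begin{equation}\label{duh}
\la z(t),\phi\ra=i\int_0^{\pm\infty}\la\cL z(t+s),e^{is\Delta}\phi\ra\,ds
\end{equation}
for all $t$, all Schwartz functions $\phi$ and both signs. The integrals converge absolutely by the dispersive estimate.

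\begin{lemma}\label{compact}
\begin{enumerate}
\item[(a)] If $g_k\to g$ in $\cX$ and $U_k\in\cK_M(g_k)$, then a subsequence of $U_k$ converges in $C_{\rm loc}(\R;L^2_{\rm loc})$ to an element of $\cK_M(g)$.
\item[(b)] Let $g\in\cX$ and let $\psi$ be a solution with $\sup_{t\ge0}\|\psi(t)\|_{\cH}\le M$. Then $e^{-it\Delta}\psi(t)$ has a weak limit $\psi_+$ in $H^1$ as $t\to\infty$. For any $t_k\to\infty$ and $x_k\in\R^n$, the conclusion of (a) holds for $U_k=\psi(t_k+\cdot,x_k+\cdot)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{Fbound}, $\partial_tU_k$ is bounded in $H^{-1}$. The Rellich and Arzel\`a--Ascoli theorems give a limit $U$, which obeys the same $\cH$ bound. For each $s$, $F_{g_k}(U_k(s))\to F_g(U(s))$ in $L^1_{\rm loc}$, with a uniform bound in $L^{p_0}$. Thus $U$ is a solution. The integrand in \eqref{duh} is $O(\la s\ra^{-\kappa_0})$, so \eqref{duh} passes to the limit.

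(b) The derivative of $\la\psi(t),e^{it\Delta}\phi\ra$ is $O(\la t\ra^{-\kappa_0})$, which gives $\psi_+$. The function $U_k$ satisfies the forward formula \eqref{duh} up to a translate of the free wave $e^{i(t+t_k)\Delta}\psi_+$. It satisfies the backward formula, stopped at $s=-t-t_k$, up to a translate of $e^{i(t+t_k)\Delta}\psi(0)$. Both free waves tend to zero in $L^p$ for $2<p<2^*$. Now argue as in (a).
\end{proof}

\subsection{Regularity of non-radiative solutions}
In this subsection $I$ ranges over unit intervals. Define
\begin{gather*}
\|z\|_{\ul}=\sup_{I,m}\|z\|_{L^2(I\times\square_m)},\qquad \|G\|_Y=\sup_I\|G\|_{L^1(I;L^{8/7}\cap L^2)},\\
\|z\|_X=\sup_I\|z\|_{(L^\infty(I;L^2)\cap L^2(I;L^{2^*}))+L^\infty(I;L^8)},\qquad
DG(t)=i\int_t^\infty e^{i(t-s)\Delta}G(s)\,ds .
\end{gather*}
The space-time norm $H^k_{\ul}$ is defined like $\|\cdot\|_{\ul}$. The operator $D$ commutes with space-time translations.

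\begin{lemma}\label{smoothing}
There is $c>0$ such that $\|DG\|_X\lesssim\|G\|_Y$ and $\|(1-\Pi_N)DG\|_{\ul}\lesssim N^{-c}\|G\|_Y$ for $N\ge1$.
\end{lemma}
\begin{proof}
Let $\|G\|_Y=1$ and $T\ge1$. The part of the integral with $s>t+T$ is $O(T^{-1/8})$ in $L^8$, because $3n/8\ge9/8$. On the remaining part use Minkowski's inequality. With $T=1$, the Strichartz estimate gives the first claim. Local smoothing gives
$\|P_{>N'}DG\|_{\ul}\lesssim TN'^{-1/2}+T^{-1/8}$.

The function $z=P_{\le N'}DG$ is bounded in $L^\infty(I;L^2(\square_m))$, and $\partial_tz$ is $O(N'^2)$ in $L^1(I;L^2(\square_m))$. Hence $\|z(\cdot+s)-z\|_{\ul}\lesssim N'|s|^{1/2}$, and so $\|P^t_{>N/4}z\|_{\ul}\lesssim N'N^{-1/2}$. Take $N'=N^{1/4}$ and $T=N'^{1/4}$.
\end{proof}

\begin{proposition}\label{reg}
There is $k_1=k_1(n)$ with the following property. Let $g,g'\in\cX_0$, $\|g'\|_{k_1}\le M$ and $U\in\cK_M(g')$. Then for all $k$ and all $N\ge1$,
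\begin{gather}
\|(1-\Pi_N)U\|_{\ul}\le C(k,M,\|g\|_{k+k_1})\big(N^{-k}+\|F_{g'}(U)-F_g(U)\|_Y\big),\label{env}\\
\|U\|_{C^k(\R^{1+n})}\le C(k,M,\|g'\|_{k+k_1}).\label{Ck}
\end{gather}
\end{proposition}
\begin{proof}
Write $F=F_{g'}(U)=F^{\rm loc}(U)+VU$, where $V$ is the Hartree potential. Then $F\in Y$ and $U=DF$. By \eqref{mass}, $V$, $\partial_tV$ and their spatial gradients are bounded in $L^\infty_t(L^1\cap L^\infty)$.

\smallskip\noindent{\bf H\"older bound when $n\le5$.}
Let $z$ be a difference quotient of $U$ or of $\partial_tU$, with step at most $1$. Let $\tilde U$ be the corresponding translate of $U$. Suppose that $z=D\cL z$ with $\cL z\in Y$, and that
\begin{equation}\label{absorb}
|\cL z|\le\sd|z|+|G|,\qquad \sd=C\min\{1,|U|^2+|\tilde U|^2\}+|V|,\qquad\|G\|_Y\lesssim1 .
\end{equation}
We claim that $\|z\|_X\lesssim1$, uniformly in the step.

By Lemma \ref{cubes}, on each $I$ the function $\sd$ is as small as we wish in $L^\infty_t(L^{4/3}\cap L^n)$ outside boundedly many cubes. H\"older's inequality therefore gives, for every $\eta>0$,
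\[
\|\cL z\|_Y\le C+\eta\|z\|_X+C_\eta\|z\|_{\ul}.
\]
By Lemma \ref{smoothing}, $\|z\|_X\lesssim\|\cL z\|_Y$ and $\|z\|_{\ul}\le\|\Pi_Nz\|_{\ul}+CN^{-c}\|\cL z\|_Y$. Also $\|\Pi_Nz\|_{\ul}\lesssim N^2M$. Choosing $\eta$ small and then $N$ large proves the claim.

Time difference quotients of $U$ satisfy \eqref{absorb}. Hence $\partial_tU\in X$, and the equation gives $(1-\Delta)U\in X$. Since $n\le5$, Sobolev embedding shows that $\nabla U$ is bounded in $L^2(I;L^n+L^\infty)$. We also obtain $\partial_tF\in Y$ and $\partial_tU=D\partial_tF$.

Next let $z$ be a spatial difference quotient of $\partial_tU$. The terms of $G$ which come from $V$ are bounded in $Y$. The other term is bounded by $\sd$ times the product of a difference quotient of $U$ and a translate of $\partial_tU$. This product is bounded in
\[
L^2(I;L^n+L^\infty)\cdot L^2(I;L^{2^*}+L^8)\subset L^1(I;L^2+L^8),
\]
and $\sd\in L^\infty_t(L^1\cap L^\infty)$. So \eqref{absorb} holds, and $\nabla\partial_tU\in X$. By the equation, $U(t)$ is uniformly bounded in $H^3(\square_m)$, and hence in $C^{1/2}$. For $n\ge6$ the H\"older bound is part of the hypothesis.

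\smallskip\noindent{\bf Nonlinear estimates.}
The H\"older bound gives $\omega_m:=\sup_{I\times\square_m}|U|\lesssim\mu_m^{1/(n+1)}$. Thus $(\mu_m)\in\ell^2$ and $(\omega_m)\in\ell^{2n+2}$, uniformly in $I$. The same is true for $u=\Pi_NU$, and we enlarge $\mu_m,\omega_m$ to cover both functions. We claim that, for each of the $n+1$ coordinate derivatives $\partial$,
\begin{equation}\label{tame}
\|F_g(U)-F_g(u)\|_Y\lesssim\|U-u\|_{\ul},\qquad\|\partial^kF_g(u)\|_Y\lesssim\|u\|_{H^k_{\ul}} .
\end{equation}
Since $\|G\|_Y\lesssim\sup_I\sum_m\|G\|_{L^2(I\times\square_m)}$, it suffices to prove these bounds on each $I\times\square_m$ with constants summable in $m$.

For the local term, the mean value theorem and Moser's estimate give the constant $C\omega_m^{2n+2}$, because $f$ is flat at zero. For the Hartree term, at each time,
\[
\|(W*(u_1\bar u_2))u_3\|_{L^2(\square_m)}\lesssim\sum_{m'}\la m-m'\ra^{-n-1}\|u_1\|_{L^2(\square_{m'})}\|u_2\|_{L^2(\square_{m'})}\|u_3\|_{L^2(\square_m)} .
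\]
Spatial derivatives of the convolution are put on $W$. For time derivatives, use the Gagliardo--Nirenberg inequality
\[
\|\partial_t^ju\|_{L^{2k/j}(I;L^2(\square_m))}\lesssim\mu_m^{1-j/k}\|u\|_{H^k_{\ul}}^{j/k}.
\]
In every case the constant is at most $C\sum_{m'}\la m-m'\ra^{-n-1}(\mu_m^2+\mu_{m'}^2)$, which is summable. This proves \eqref{tame}.

\smallskip\noindent{\bf Conclusion.}
Let $k$ be even, $a_N=\|(1-\Pi_N)U\|_{\ul}$ and $\eps=\|F-F_g(U)\|_Y$. We have $(1-\Pi_N)U=(1-\Pi_N)D(1-\Pi_{N/2})F$. Lemma \ref{smoothing}, Bernstein's inequality and \eqref{tame} give, for dyadic $N$,
\[
a_N\le CN^{-c}\Big(\eps+N^{-k}+\sum_{N'\le N\text{ dyadic}}(N'/N)^ka_{N'}\Big).
\]
The sequence $e_N=N^{1-k}+\eps$ satisfies $\sum_{N'\le N}(N'/N)^ke_{N'}\lesssim e_N$. Since $CN^{-c}$ is small for large $N$, induction gives $a_N\lesssim e_N$. This is \eqref{env}. Taking $g=g'$ and using Sobolev embedding gives \eqref{Ck}.
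\end{proof}

\section{Oscillating perturbations}\label{sec:osc}
\subsection{Setup and approximate solution}
Fix $g=(W,f)\in\cX_0$, a number $M$, and the following data:
\begin{itemize}
\item a vector $y\in\R^n\setminus\{0\}$, an open interval $\cJ\Subset(0,\infty)$, and $\beta\in C_c^\infty(\cJ;[0,1])$;
\item a real polynomial $\varphi$ with $\varphi'>0$ on $\overline\cJ$;
\item a finite set $\cC=-\cC\subset\R\setminus\{0\}$ and numbers $\gamma_c=\gamma_{-c}>0$ for $c\in\cC$.
\end{itemize}
Let $\theta_\lambda(x)=\lambda^{2n}\theta(\lambda^2x)$ be the convolution kernel of $P_{\le\lambda^2}$. Let $K$ be a large multiple of $3$. For $\lambda\to\infty$ define
\begin{gather*}
\eps=\lambda^{-K},\qquad h(s)=\beta(s)\sum_{c\in\cC}\gamma_ce^{ic\lambda\varphi(s)},\qquad \cT q=q(\cdot-y)+q(\cdot+y),\\
g_\lambda=(W+\eps\,\cT\theta_\lambda,\ f+\eps h)\in\cX_0 .
\end{gather*}
Then
\begin{equation}\label{close}
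\|g_\lambda-g\|_k\lesssim\lambda^{2n+2k-K}.
\end{equation}

\begin{assumption}\label{asp}
For each large $\lambda$ we are given $U\in\cK_M(g_\lambda)$. There are $R_0,\tau_0,c_0>0$, independent of $\lambda$, such that $\rho=|U|^2$ satisfies:
\begin{enumerate}
\item[(i)] if $\rho(t,x)\in\cJ$, then $|x|\le R_0\la t\ra$;
\item[(ii)] if $\rho(t,x)\in\cJ$ and $|t|\le2\tau_0$, then $|\nabla\rho(t,x)|\ge c_0$.
\end{enumerate}
\end{assumption}

In this section, implied constants may depend on everything except $\lambda$. However, {\bf an exponent $C$ in $\lambda^C$ depends only on $n$}, and in particular not on $K$. We assume $K\ge K_0(n)$ with $K_0(n)$ large. By \eqref{Ck} and \eqref{close}, $U$ is bounded in $C^{K/3}(\R^{1+n})$.

We use the following terms.
\begin{itemize}
\item A quantity is \emph{negligible} if it is $O(\lambda^{-l})$ for all $l$. Source terms are measured in $L^\infty_t(L^1\cap L^\infty)$.
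\item $\sa\in S^m$ means that $\|\partial_{t,x}^\alpha\sa\|_\infty\le\lambda^{m+o(1)}$ for each $\alpha$.
\item A source is \emph{slow} if all its space-time derivatives are $O(\lambda^C)$ in $L^\infty_t(L^1\cap L^\infty)$. It is \emph{spatially slow} if this holds for its spatial derivatives.
\item A \emph{background} is a function $u=\Pi_\Lambda U$ with $\Lambda\to\infty$ and $\Lambda=\lambda^{o(1)}$.
\end{itemize}
Each derivative of a background $u$ is at most $\lambda^{o(1)}$ in $L^\infty_t(L^2\cap L^\infty)$. Also $u$ is bounded in $C^{K/3}$, and $u-U\to0$ in $C^{K/3-1}$.

Given a background, put $\rho_0=|u|^2$. The real-linear operator $A=F_g'(u)$ is
\begin{equation}\label{A}
\begin{gathered}
Az=\sa_1z+\sa_2\bar z+2u\,W*\re(\bar uz),\\
\sa_1=W*\rho_0+f(\rho_0)+\rho_0f'(\rho_0),\qquad\sa_2=f'(\rho_0)u^2.
\end{gathered}
\end{equation}
For $j\in\mathbb Z$ define
\[
\phi_j(t,x)=\varphi(\rho_0(t,x-jy)),\qquad\Sigma_j=\{(t,x):\ |t|\le2\tau_0,\ \rho_0(t,x-jy)\in\supp\beta\}.
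\]
By Assumption \ref{asp}, $\Sigma_j$ is bounded and $|\nabla\phi_j|\gtrsim1$ on it. On the slab $|t|\le2\tau_0$, let $\cW_j^m$ be the space of finite sums of terms $\sa e^{ic\lambda\phi_j}$, with $c\ne0$ fixed and $\sa\in S^m$ supported in $\Sigma_j$.

By integration by parts, the convolution of $W$ with such a term is negligible. Hence, up to a negligible error,
\[
(\cL-A)(\sa e^{ic\lambda\phi_j})\in-\lambda^2c^2|\nabla\phi_j|^2\sa e^{ic\lambda\phi_j}+\cW_j^{m+1}.
\]
Dividing by the leading coefficient and iterating finitely many times, we can solve $(\cL-A)w=G+O(\eps^4)$ with $w\in\cW_j^{m-2}$, for any $G\in\cW_j^m$.

For $w_1,w_2$ in sums of these spaces, put $\rho_1=2\re(\bar uw_1)$ and $\rho_2=2\re(\bar uw_2)+|w_1|^2$. Convolution with $\theta_\lambda$ changes $|u+\eps w_1+\eps^2w_2|^2$ by a negligible amount. So for bounded $w_1,w_2$, Taylor's formula gives
\begin{equation}\label{taylor}
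F_{g_\lambda}(u+\eps w_1+\eps^2w_2)=F_g(u)+\eps(Aw_1+G_1)+\eps^2(Aw_2+G_2)+\eps^3G_3+O(\lambda^C\eps^4).
\end{equation}
Here, with $h,h',h''$ evaluated at $\rho_0$ and $F_g'',F_g'''$ at $u$,
\begin{align*}
G_1&=(h+\cT\rho_0)u,\\
G_2&=\tfrac12F_g''(w_1,w_1)+(h+\cT\rho_0)w_1+(h'\rho_1+\cT\rho_1)u,\\
G_3&=F_g''(w_1,w_2)+\tfrac16F_g'''(w_1,w_1,w_1)+(h+\cT\rho_0)w_2+(h'\rho_1+\cT\rho_1)w_1\\
&\qquad+(h'\rho_2+\tfrac12h''\rho_1^2+\cT\rho_2)u .
\end{align*}

\noindent{\bf First order.} The term $(\cT\rho_0)u$ is slow. Let $w_1\in\cW_0^{-2}$ solve $(\cL-A)w_1=hu+O(\eps^4)$. Then
\[
\rho_1\in-2\lambda^{-2}\rho_0\beta(\rho_0)|\nabla\phi_0|^{-2}\sum_cc^{-2}\gamma_ce^{ic\lambda\phi_0}+\cW_0^{-3}.
\]

\noindent{\bf Second order.} Up to negligible terms, $G_2$ is the sum of a slow source $G_2^s$, an element of $\cW_0^{-1}$, and $(\cT\rho_1)u\in\cW_1^{-2}+\cW_{-1}^{-2}$. Let $w_2$ solve $(\cL-A)w_2=G_2-G_2^s+O(\eps^4)$ by the above procedure. Then
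\begin{equation}\label{w2}
\begin{gathered}
w_2\in2\lambda^{-4}u\,\cT\Gamma+\cW_0^{-3}+\cW_1^{-5}+\cW_{-1}^{-5},\\
\Gamma:=\rho_0\beta(\rho_0)|\nabla\phi_0|^{-4}\sum_cc^{-4}\gamma_ce^{ic\lambda\phi_0}.
\end{gathered}
\end{equation}
Note that $\Gamma$ is real.

\noindent{\bf Third order.} Up to negligible terms, $G_3$ is the sum of a spatially slow source, elements of $\cW_j^0$ with $|j|\le2$, and a \emph{two-phase part} $G_*$. The latter is a finite sum of terms $\sa e^{i\lambda(c\phi_0+c'\phi_{\pm1})}$ with $c,c'\in\cC$ and $\sa$ supported in $\Sigma_0\cap\Sigma_{\pm1}$.

These terms come from $F_g''(w_1,w_2)$, $hw_2$, $(\cT\rho_1)w_1$ and $h'\rho_2u$. Their amplitudes have orders $-6$, $-4$, $-4$ and $-3$, respectively. Therefore
\begin{equation}\label{Gstar}
G_*=4i\lambda^{-3}\rho_0u\,\varphi'(\rho_0)\beta(\rho_0)\Big(\sum_cc\gamma_ce^{ic\lambda\phi_0}\Big)\cT\Gamma
+(\text{two-phase terms with }\sa\in S^{-4}).
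\end{equation}

Fix $\chi\in C_c^\infty((-2\tau_0,2\tau_0))$ with $\chi=1$ near $[-\tau_0,\tau_0]$. Set
\[
w=w[u]=\chi(t)(\eps w_1+\eps^2w_2),\qquad z=U-u-w .
\]
The remainder $z$ is non-radiative, because $u$ is a convolution of $U$ and $w$ has compact support.

\subsection{Incoming/outgoing estimate}
The approximation is useful only near $t=0$ or far from the oscillating term. A \emph{region} is a set
\[
\Omega(\tau,\sigma)=\{|t|\le\tau\}\cup\{|x|\ge\lambda^\sigma|t|\},\qquad0<\tau<\tau_0,\quad\sigma>0 .
\]
An \emph{enlargement} $\Omega'$ of $\Omega$ is obtained by strictly increasing $\tau$ and strictly decreasing $\sigma$. The distance from $\Omega$ to the complement of $\Omega'$ is $\gtrsim1$. At equal times it is $\gtrsim\lambda^\sigma$.

Fix $0\le\vartheta\in C_c^\infty(\R^n)$ with $\|\vartheta\|_2=1$. Put
\[
\vartheta_{x,\xi}(x')=e^{i\xi\cdot x'}\vartheta(x'-x),\qquad\tilde z(t,x,\xi)=\la z(t),\vartheta_{x,\xi}\ra .
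\]
Then $z=(2\pi)^{-n}\iint\tilde z\,\vartheta_{x,\xi}\,dx\,d\xi$. Moreover, for all $\alpha$ and $l$,
\begin{equation}\label{packet}
\begin{gathered}
e^{is\Delta}\vartheta_{x,\xi}(x')=e^{i\xi\cdot x'-is|\xi|^2}(e^{is\Delta}\vartheta)(x'-x-2s\xi),\\
|\partial^\alpha e^{is\Delta}\vartheta(x')|\lesssim\la s\ra^{-n/2}\la x'/\la s\ra\ra^{-l}.
\end{gathered}
\end{equation}

Fix $\delta\in(0,1/2]$ and one of the two families
\[
B_L=\{|\xi|\ge\lambda^\delta/L\}\quad\text{(exterior)},\qquad B_L=\{\lambda^\delta/L\le|\xi|\le L\lambda^\delta\}\quad\text{(annular)},
\]
indexed by constants $L\ge1$. A \emph{zone} is a set $Z=\Omega(\tau,\sigma)\times B_L$ with $\sigma<\delta$. Define
\[
|z|_Z=\sup_Z|\tilde z|,\qquad
[H]_Z=\sup_{(t,x,\xi)\in Z}\int_{\{s:\ s\,x\cdot\xi\ge0\}}|\la H(t+s),e^{is\Delta}\vartheta_{x,\xi}\ra|\,ds .
\]
Thus outgoing packets are followed into the future and incoming packets into the past. For $x=0$ the integral is over all of $\R$.

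\begin{lemma}\label{inout}
Let $Z=\Omega\times B_L$ be a zone, let $\Omega'$ be an enlargement of $\Omega$, and let $Z'=\Omega'\times B_{2L}$. The following hold up to negligible errors.
\begin{enumerate}
\item[(a)] $[H]_Z\lesssim\|1_{\Omega'}H\|_{L^\infty_tL^{8/7}_x}$, provided that $\|H\|_{L^\infty_tL^{8/7}_x}\lesssim\lambda^C$.
\item[(b)] $[H]_Z=0$ if $H$ is spatially slow.
\item[(c)] $[Az]_Z\le\lambda^{-\delta/4}|z|_{Z'}$.
\end{enumerate}
Consequently, if $\zeta$ is a power of $\lambda$ and $[\cL z-Az]_Z=O(\zeta)$ for every zone, then $|z|_Z=O(\zeta)$ and $[Az]_Z=O(\lambda^{-\delta/4}\zeta)$ for every zone.
\end{lemma}
\begin{proof}
Let $(t,x,\xi)\in Z$ and $s\,x\cdot\xi\ge0$. Then $|x+2s\xi|\ge\frac12(|x|+\lambda^\sigma|s|)$. Suppose that $(t+s,x')\notin\Omega'=\Omega(\tau',\sigma')$. If $|t|\le\tau$, then $|s|\ge\tau'-\tau$. If $|t|>\tau$, then $|x|\ge\lambda^\sigma|t|$. In both cases $|x+2s\xi|\gtrsim\lambda^\sigma(\la s\ra+|t|)$. Since $|x'|<\lambda^{\sigma'}|t+s|$, we get
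\begin{equation}\label{miss}
|x'-x-2s\xi|\gtrsim\lambda^\sigma\la s\ra .
\end{equation}
By \eqref{packet}, the $L^8$ norm of the packet is $O(\la s\ra^{-9/8})$. By \eqref{miss}, its $L^8$ norm outside $\Omega'$ is $O(\lambda^{-l}\la s\ra^{-9/8})$ for all $l$. This proves (a). Integration by parts in $x'$ proves (b).

The last term of $Az$ in \eqref{A} is spatially slow. For $\sa_1z$, insert the inversion formula. By \eqref{packet} and integration by parts,
\[
|\la\sa_1(t+s)\vartheta_{x',\xi'},e^{is\Delta}\vartheta_{x,\xi}\ra|\lesssim\sd_l(t+s,x')\la\xi-\xi'\ra^{-l}\la s\ra^{-n/2}\Big\la\frac{x'-x-2s\xi}{\la s\ra}\Big\ra^{-l},
\]
where $\sd_l(t,x')=\sum_{|\alpha|\le l}\int_{x'+\supp\vartheta}|\partial_x^\alpha\sa_1(t)|$. Each space-time derivative of $\sa_1$ is at most $\lambda^{o(1)}$ in $L^\infty_tL^1_x$. Hence $\int\sup_{t\in I}\sd_l\,dx'\le\lambda^{o(1)}$, uniformly over unit intervals $I$.

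The points $(t+s,x',\xi')\notin Z'$ contribute a negligible amount, by \eqref{miss} or because $|\xi-\xi'|\gtrsim\lambda^\delta$. For the other points, integrate first over $s\in[j,j+1]$. Their contribution is at most
\[
\lambda^{o(1)}|z|_{Z'}\sum_{j\in\mathbb Z}\la j\ra^{-3/2}\min\{1,\la j\ra/|\xi|\}\lesssim\lambda^{o(1)}|\xi|^{-1/2}|z|_{Z'} .
\]
The term $\sa_2\bar z$ is treated in the same way, since $B_{2L}=-B_{2L}$. This proves (c).

Finally, \eqref{duh} and (c) give $|z|_Z\le\lambda^{-\delta/4}|z|_{Z'}+O(\zeta)$. Since $\tilde z$ is bounded, finitely many iterations yield the last claim.
\end{proof}

\subsection{Estimate of the remainder}
\begin{proposition}\label{expansion}
Under Assumption \ref{asp}, there is a background $u$ with the following properties.
\begin{enumerate}
\item[(a)] $|U-u-\eps w_1-\eps^2w_2|\lesssim\lambda^C\eps^3$ for $|t|\le\tau_0/2$.
\item[(b)] Let $m\le n+4$. Suppose that $[\chi G_*]_Z=O(\lambda^{-m})$ for every annular zone with $\delta=1/2$. Then, for $|\xi|\sim\lambda^{1/2}$,
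\[
\int_\R\la\chi(s)G_*(s),e^{is\Delta}\vartheta_{0,\xi}\ra\,ds=O(\lambda^{-m-1/8}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $q\prec\eta$ if $\sup_\Omega|q|=O(\lambda^C\eta)$ for every region $\Omega$. We will use the following diagonal argument twice. Suppose that $(1-\Pi_{\lambda^\delta})q\prec\eta$ for each small $\delta>0$. The exponent $C$ does not depend on $\delta$, and countably many regions suffice. So, after increasing $C$ by one, the same bound holds for $\delta=\delta(\lambda)$ tending to zero slowly enough.

\smallskip\noindent{\bf Initial background.}
We have $\|F_{g_\lambda}(U)-F_g(U)\|_Y\lesssim\eps$. By \eqref{env}, $\|(1-\Pi_{\lambda^\delta})U\|_{\ul}=O(\eps)$ for each $\delta>0$. Frequencies above $\lambda^{20}$ contribute $O(\eps^4)$ in $L^\infty$, by the $C^{K/3}$ bound. For lower frequencies we use Bernstein's inequality. Thus $(1-\Pi_{\lambda^\delta})U\prec\eps$. The diagonal argument gives a background with $z\prec\eps$.

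Suppose now that a background satisfies $z\prec\eta$, where $\eta$ is a power of $\lambda$ in $[\eps^3,\eps]$. We construct another one with remainder $\prec\zeta:=\max\{\eta^{5/4},\eps^3\}$. Five such steps give $z\prec\eps^3$, and hence (a).

\smallskip\noindent{\bf Equation for $z$.}
Define $E$ by
\begin{equation}\label{zeq}
\cL z=Az+H_s+\eps^3\chi G_3+E,\qquad H_s=F_g(u)+\eps(\cT\rho_0)u+\eps^2\chi G_2^s-\cL u .
\end{equation}
The source $H_s$ is slow, since $\cL u=\Pi_\Lambda F_{g_\lambda}(U)$. The error $E$ is $O(\lambda^C)$ in $L^\infty_t(L^1\cap L^\infty)$. We claim that, for every region,
\begin{equation}\label{E}
\|1_\Omega E\|_{L^\infty_t(L^{8/7}\cap L^\infty)}\lesssim\lambda^C(\eta^{5/4}+\eps\eta+\eps^4)\lesssim\lambda^C\eta^{5/4}.
\end{equation}

Indeed, on $\Omega$,
\[
E=F_{g_\lambda}(u+w+z)-F_{g_\lambda}(u+w)-Az+O(\lambda^C\eps^4).
\]
For $|t|\le\tau$ this follows from \eqref{taylor} and the equations for $w_1,w_2$. The rest of $\Omega$ is at distance $\gtrsim\lambda^\sigma$ from $\supp w$. There $h(\rho_0)=0$ by Assumption \ref{asp}(i), and $\chi G_2^s,\chi G_3$ are negligible, so the formula holds again.

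In this expression, the terms with a factor $w$ or $\eps$ are $O(\lambda^C\eps\eta)$. The others are bounded by trilinear expressions with two factors $z$ and a third factor bounded in $L^2\cap L^\infty$. Put one factor $z$ in $L^\infty$, the other in $L^{8/3}$, and the third factor in $L^2$. Then use $\|z\|_{8/3}\le\|z\|_2^{3/4}\|z\|_\infty^{1/4}$. The $L^\infty$ bound is immediate. Inside the convolutions, $z$ may be restricted to an enlargement of $\Omega$ at a negligible cost. This proves \eqref{E}.

\smallskip\noindent{\bf High spatial frequencies.}
Fix a small $\delta>0$ and use exterior zones. By \eqref{zeq}, \eqref{E} and Lemma \ref{inout}, $|z|_Z=O(\lambda^C\zeta)$ for every zone. Apply $P_{\le\lambda^{20}}P_{>\lambda^\delta}$ to the inversion formula. Up to a negligible error, only $\lambda^\delta/2\le|\xi|\le4\lambda^{20}$ contributes, so the integration in $\xi$ costs a factor $\lambda^{20n}$. Also $P_{>\lambda^{20}}z=O(\eps^4)$, since $z$ is bounded in $C^{K/3}$. Hence $P_{>\lambda^\delta}z\prec\zeta$.

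\smallskip\noindent{\bf High temporal frequencies.}
Let $\Theta=\lambda^{3\delta}/L$ and $N(\Omega,L)=\sup_\Omega|P^t_{>\Theta}z|$. The function $P^t_{>\Theta}P_{\le\lambda^\delta}z$ is the time convolution of $\Theta^{-1}P^t_{>\Theta/2}P_{\le\lambda^\delta}\partial_tz$ with a kernel which is bounded in $L^1$ and decays rapidly on the scale $\Theta^{-1}$. Substitute \eqref{zeq} for $\partial_tz$.

The Laplacian costs $\lambda^{2\delta}$. The term $P^t_{>\Theta/2}H_s$ is negligible. So is $P^t_{>\Theta/2}AP^t_{\le\Theta/8}z$, because the coefficients of $A$ are in $S^0$. Therefore
\[
N(\Omega,L)\lesssim\lambda^{-\delta}N(\Omega',8L)+\lambda^C\zeta .
\]
Finitely many iterations give $P^t_{>\lambda^{3\delta}}z\prec\zeta$. Together with the previous step, this gives $(1-\Pi_{\lambda^{4\delta}})z\prec\zeta$.

\smallskip\noindent{\bf The new background.}
By the diagonal argument, there is $\Lambda'=\lambda^{o(1)}$ with $\Lambda'\ge2\Lambda$ and $(1-\Pi_{\Lambda'})z\prec\zeta$. Let $u'=\Pi_{\Lambda'}U$. We have $\Pi_{\Lambda'}u=u$, and $\Pi_{\Lambda'}w$ is negligible. So, up to negligible terms,
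\[
u'-u=\Pi_{\Lambda'}z\prec\eta,\qquad U-u'-w[u']=(1-\Pi_{\Lambda'})z+w[u]-w[u'] .
\]
Since $u'-u\in S^0$, interpolation shows that each derivative of $u'-u$ is $O(\lambda^C\eta)$ on each slab $|t|\le\tau<\tau_0$.

The functions $w_1,w_2$ come from a fixed finite recursion. Their amplitudes are sums of negative powers of $\lambda$ times smooth functions of finitely many derivatives of $u$, of $W*\rho_0$, and of their translates. Varying the phases costs one factor $\lambda$. Differentiating along the segment from $u$ to $u'$, we find $w[u]-w[u']\prec\eps\eta\le\zeta$. This completes the inductive step and proves (a).

\smallskip\noindent{\bf Proof of (b).}
Use the final background, so that \eqref{E} holds with $\eta=\eps^3$. In annular zones with $\delta=1/2$ we have $|\xi|\ll\lambda$. So the elements of $\cW_j^0$ in $G_3$ contribute negligibly, by integration by parts. The same is true of the spatially slow sources. For $K\ge K_0(n)$ it follows that
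\[
[\cL z-Az-\eps^3\chi G_*]_Z\lesssim\lambda^C\eps^{15/4}\lesssim\eps^3\lambda^{-m-1}.
\]
Lemma \ref{inout} now gives $[Az]_Z=O(\eps^3\lambda^{-m-1/8})$. Subtracting the two formulas \eqref{duh} gives $\int_\R\la\cL z(s),e^{is\Delta}\vartheta_{0,\xi}\ra\,ds=0$, and (b) follows.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
\subsection{Persistence}
\begin{lemma}\label{persist}
There is a dense $G_\delta$ set $\cG_0\subset\cX_0$ with the following property. Let $g\in\cG_0$, $M\in\mathbb N$, $U_*\in\cK_M(g)$ and $r>0$. Then for every $g'$ in an open neighborhood $\mathcal O_r$ of $g$ there is $U\in\cK_M(g')$ with
\begin{equation}\label{near}
\|U(0)-U_*(0)\|_{L^2\cap C^3}\le r,\qquad\|U\|_{C^5(\R^{1+n})}\le C_0,
\end{equation}
where $C_0$ depends only on $g$ and $M$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ range over the closed balls in $L^2$ with rational radius and center in a fixed countable dense set. These balls are weakly closed. By Lemma \ref{compact}(a), each set
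\[
\{g\in\cX_0:\ U(0)\in\mathcal B\text{ for some }U\in\cK_M(g)\}
\]
is closed, so its boundary is nowhere dense. Let $\cG_0$ be the complement of these countably many boundaries. If $g\in\cG_0$ lies in one of these sets, then it lies in its interior. This gives closeness in $L^2$. The remaining claims follow from \eqref{Ck} and interpolation.
\end{proof}

Let $\rho_*=|U_*|^2$. By \eqref{near} and \eqref{mass},
\begin{equation}\label{rhonear}
\|\rho(t)-\rho_*(0)\|_{C^2}+\|\partial_t\rho(t)-\partial_t\rho_*(0)\|_{C^1}\le C(C_0)(r+|t|).
\end{equation}

\begin{lemma}\label{check}
Let $s_1>0$ be a regular value of $\rho_*(0)$, and let $\cJ$ be a sufficiently short interval around $s_1$. If $r$ and $\tau_0$ are small, then all $U$ as in Lemma \ref{persist} satisfy (i) and (ii) of Assumption \ref{asp} with the same constants.
\end{lemma}
\begin{proof}
The function $\rho_*(0)$ tends to zero at infinity, so (ii) follows from \eqref{rhonear}. By \eqref{mass},
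\[
\int_{|x|\ge L}\rho(t)\le\int_{|x|\ge L/2}\rho(0)+CM^2|t|/L .
\]
Take $L=R_0\la t\ra/2$. By the $L^2$ part of \eqref{near}, the right side is as small as we wish for $R_0$ large and $r$ small. Since $\rho$ is uniformly Lipschitz, $\rho<\inf\cJ$ for $|x|\ge R_0\la t\ra$. This is (i).
\end{proof}

In the next two subsections, $K$ is chosen last. By \eqref{close}, we can choose it so that $g_\lambda\in\mathcal O_r$ for all large $\lambda$. Then Section \ref{sec:osc} applies, and \eqref{rhonear} holds also for $\rho_0$, up to $o(1)$.

\subsection{Conservation of widths}
\begin{definition}
Let $s_0>0$ and let $e$ be a unit vector. The pair $(s_0,e)$ is \emph{admissible} for $\rho(t)$ if:
\begin{itemize}
\item $s_0$ is a regular value of $\rho(t)$;
\item on $\{\rho(t)\ge s_0\}$, the function $e\cdot x$ has a unique maximum point $x_+(t)$ and a unique minimum point $x_-(t)$;
\item $\nabla^2\rho(t,x_\pm(t))$ is negative definite on $e^\perp$.
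\end{itemize}
The \emph{width} is $d(t)=e\cdot(x_+(t)-x_-(t))$.
\end{definition}

Admissibility is stable under small $C^2$ perturbations. By the implicit function theorem, $x_\pm$ are smooth in $t$. We have $\nabla\rho(x_\pm)=\mp|\nabla\rho(x_\pm)|e$, and hence
\begin{equation}\label{dprime}
d'=\frac{\partial_t\rho}{|\nabla\rho|}(x_+)+\frac{\partial_t\rho}{|\nabla\rho|}(x_-).
\end{equation}

Admissible pairs exist whenever $\rho(t)\ne0$. Take a regular value $s_0\in(0,\max\rho(t))$, let $x_\pm$ realize the diameter of $\{\rho(t)\ge s_0\}$, and let $e$ be the direction of $x_+-x_-$. The set lies in the ball with center $x_\mp$ whose boundary passes through $x_\pm$. This gives both the uniqueness and the Hessian condition.

\begin{proposition}\label{width}
Let $g\in\cG_0$ and $U_*\in\cK_M(g)$. If $(s_0,e)$ is admissible for $\rho_*(t_0)$, then its width satisfies $d'(t_0)=0$.
\end{proposition}
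\begin{proof}
Translate so that $t_0=0$ and $x_+(0)=0$. Write $x_\pm=x_\pm(0)$, and suppose that $d_1:=d'(0)\ne0$.

\smallskip\noindent{\bf Choice of the perturbation.}
Take
\begin{gather*}
y=x_+-x_-,\qquad c_\pm=|\nabla\rho_*(0,x_\pm)|^{-1},\qquad\cC=\{c_+,-c_+,c_-,-c_-\},\\
\gamma_c=1,\qquad\varphi(s)=s-\tfrac\kappa2(s-s_0)^2 .
\end{gather*}
For $c,c'\in\cC$, the gradient at $x=0$ of
\begin{equation}\label{phases}
c\,\varphi(\rho_*(0,x))+c'\varphi(\rho_*(0,x-y))
\end{equation}
is $(c'/c_--c/c_+)e$. It vanishes only for $(c,c')=\pm(c_+,c_-)$. For $(c_+,c_-)$, the Hessian at $0$ is
\[
c_+\nabla^2\rho_*(0,x_+)+c_-\nabla^2\rho_*(0,x_-)-\kappa(c_+^{-1}+c_-^{-1})\,e\otimes e .
\]
Fix $\kappa$ so large that this is negative definite. Choose a closed ball $B_0$ centered at $0$, of radius less than $|y|/4$, on which the Hessian stays negative definite and the other gradients do not vanish.

If $\rho_*(0,x)\ge s_0$ and $\rho_*(0,x-y)\ge s_0$, then $e\cdot x\le0$ and $e\cdot x\ge0$. By uniqueness of $x_+$, this forces $x=0$. Take $\cJ\ni s_0$ short, $\beta(s_0)=1$, and $r,\tau_0$ small. By compactness and \eqref{rhonear}, the spatial projection of $\Sigma_0\cap\Sigma_1$ lies in $\frac12B_0$. That of $\Sigma_0\cap\Sigma_{-1}$ then lies in $\frac12B_0-y$.

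Let $U\in\cK_M(g_\lambda)$ be given by Lemma \ref{persist}, and let $u$ be the background of Proposition \ref{expansion}. The properties of \eqref{phases} persist for $c\phi_0+c'\phi_1$ on $[-2\tau_0,2\tau_0]\times B_0$. In particular,
\[
\Phi=c_+\phi_0+c_-\phi_1
\]
is uniformly concave on $B_0$, with a unique critical point $X(t)$ near $0$. Put $\Psi(t)=\Phi(t,X(t))$. By \eqref{dprime} and \eqref{rhonear},
\[
|X(0)|+|\Psi'(0)-d_1|\le Cr+o(1).
\]
The derivatives $X',X'',\Psi'',\Psi'''$ have bounds independent of $r$ and $K$, for large $\lambda$. The phases of $G_*$ on $B_0-y$ are translates of those on $B_0$.

\smallskip\noindent{\bf Upper bound.}
Let $|\xi|\sim\lambda^{1/2}$, and pair $G_*(t+s)$ with $e^{is\Delta}\vartheta_{x,\xi}$. All terms are negligible except those with phase $\pm\Phi$ or $\pm\Phi(\cdot+y)$. For these, stationary phase \cite[Theorem 7.7.5]{Hor}, \eqref{Gstar} and \eqref{packet} give
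\begin{equation}\label{upper}
|\la\chi G_*(t+s),e^{is\Delta}\vartheta_{x,\xi}\ra|\le\lambda^{-3-n/2+o(1)}\Big\la\frac{x+2s\xi}{\la s\ra}\Big\ra^{-2}\la s\ra^{-n/2}.
\end{equation}
For the explicit term of \eqref{Gstar}, whose amplitudes are bounded in $C^{K/3-1}$, the factor $\lambda^{o(1)}$ is a constant. The terms with amplitudes in $S^{-4}$ gain a factor $\lambda^{-1}$. Integrating over $|t+s|\le2\tau_0$, we get
\[
[\chi G_*]_Z\le\lambda^{-m_0+o(1)},\qquad m_0=3+(n+1)/2 .
\]
Proposition \ref{expansion}(b), with $m=m_0-1/16$, yields
\begin{equation}\label{small}
\mathcal I:=\int_\R\la\chi G_*(s),e^{is\Delta}\vartheta_{0,\xi}\ra\,ds=o(\lambda^{-m_0}).
\end{equation}

\smallskip\noindent{\bf Lower bound.}
Let $\vartheta$ be positive exactly on a ball $B(0,r_1)\subset B_0$. Let $\iota=-\operatorname{sgn}d_1$. Choose $\xi=\lambda^{1/2}\xi_0$ with $\xi_0\perp y$ and $|\xi_0|^2=-\iota\Psi'(0)$. Substitute $s=\lambda^{-1/2}\varsigma$ in $\mathcal I$. By \eqref{upper} and the comments after it, it suffices to evaluate the explicit term of \eqref{Gstar} for bounded $\varsigma$.

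For bounded $\varsigma$ we have $e^{is\Delta}\vartheta\to\vartheta$. The support of $\vartheta(\cdot-2\varsigma\xi_0)$ does not meet $B_0-y$, so that ball contributes $o(\lambda^{-m_0})$. On $B_0$, the critical value of $\pm\lambda\Phi(s,x')-\xi\cdot x'$ is
\[
\pm\lambda\Psi(s)-\xi\cdot X(s)\mp\tfrac12\xi_0\cdot\nabla^2\Phi(0,X(0))^{-1}\xi_0+o(1).
\]
The term with phase $\pm\Phi$ therefore contributes to the integrand
\[
\lambda^{-3-n/2}\Big(b_\pm\,\vartheta(X(0)-2\varsigma\xi_0)\,e^{i(\pm\lambda\Psi(s)+s|\xi|^2-\xi\cdot X(s))}+o(1)\Big),
\]
with $b_\pm$ independent of $\varsigma$. By \eqref{Gstar} and \eqref{w2}, $|b_\pm|\sim1$. Indeed, for small $r$, $\rho_0$ is close to $s_0$ at both $X(0)$ and $X(0)-y$.

For the sign $-\iota$, the exponent contains $2\lambda^{1/2}|\xi_0|^2\varsigma$, and the integral in $\varsigma$ tends to zero. For the sign $\iota$, the terms of order $\lambda^{1/2}\varsigma$ cancel. Hence
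\[
\lambda^{m_0}|\mathcal I|=|b_\iota|\,\Big|\int_\R\vartheta(X(0)-2\varsigma\xi_0)\,e^{i(\iota\Psi''(0)\varsigma^2/2-\xi_0\cdot X'(0)\varsigma)}\,d\varsigma\Big|+o(1).
\]
Choose $r_1$ small, in terms of $d_1$ and the bounds on $\Psi''$ and $X'$. Then choose $r$ so small that $|X(0)|\le r_1/2$. On the support of the integrand we have $|\varsigma|\le r_1/|\xi_0|$, so the phase has modulus at most $1$. Since $\vartheta\ge0$, the real part of the integral is bounded below. This contradicts \eqref{small}.
\end{proof}

\subsection{Rigid motion of the density}
\begin{proposition}\label{rigid}
Let $g\in\cG_0$ and $0\ne U_*\in\cK_M(g)$. For each $t$ there is $v(t)\in\R^n$ such that $\partial_t\rho_*+v(t)\cdot\nabla\rho_*=0$ on $\R^n$.
\end{proposition}
\begin{proof}
Fix a pair $(s_0,e)$ which is admissible on an open interval around the given time. On this interval put $v=x_+'$ and $q=\partial_t\rho_*+v\cdot\nabla\rho_*$.

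It is enough to show that $q=0$ wherever $\nabla\rho_*\ne0$. Indeed, $\nabla\rho_*$ then vanishes on the open space-time set $\{q\ne0\}$, and so does $\nabla q$. Thus $\nabla(q^2)=0$ everywhere, and $q(t,\cdot)$ is constant. The constant is zero because $\nabla\rho_*(t)\not\equiv0$.

Suppose instead that $q\ne0$ and $\nabla\rho_*\ne0$ at some point, which we take to be $(0,x_1)$. By Sard's theorem, we can move $x_1$ slightly so that $s_1=\rho_*(0,x_1)>0$ is a regular value different from $s_0$.

\smallskip\noindent{\bf Choice of the perturbation.}
Take $y=x_+(0)-x_1$, a short interval $\cJ\ni s_1$ with $s_0\notin\overline\cJ$, $\beta(s_1)=1$, and $\varphi(s)=s$. For a large integer $N_0$ let
\[
\cC=\{\pm1,\dots,\pm N_0\},\qquad\gamma_c=c^4\Big(1-\frac{|c|}{N_0+1}\Big),\qquad B(\alpha)=\sum_cc^{-4}\gamma_ce^{ic\alpha}.
\]
Then $B+1$ is the Fej\'er kernel. So $B$ has mean zero, $B\ge-1$, and $B(0)=N_0$.

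Take $r,\tau_0$ so small that $(s_0,e)$ is admissible for $|t|\le2\tau_0$, for all $U$ satisfying \eqref{near}. For each large $\lambda$, approximate $g_\lambda$ by elements of $\cG_0\cap\mathcal O_r$. By Proposition \ref{width}, the solutions given by Lemma \ref{persist} for these equations have constant width on $|t|\le2\tau_0$. Pass to the limit using Lemma \ref{compact}(a) and the $C^5$ bound. We obtain $U\in\cK_M(g_\lambda)$ which satisfies \eqref{near} and whose width $d(t)$ is {\bf constant}. Let $u$ be its background from Proposition \ref{expansion}.

\smallskip\noindent{\bf Expansion of the width.}
Let $x_\pm^0(t)$ and $d_0(t)$ be the extreme points and the width for $\rho_0$. By the implicit function theorem, $d_0\in S^0$. Since $s_0\notin\overline\cJ$, fixed neighborhoods of $x_\pm^0(t)$ do not meet $\Sigma_0$. On these neighborhoods, for $|t|\le\tau_0/2$, Proposition \ref{expansion}(a) and \eqref{w2} give
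\[
\rho=\rho_0+\eps^2\rho_2+O(\lambda^C\eps^3),\qquad\rho_2=4\lambda^{-4}\rho_0\cT\Gamma+O(\lambda^{-5+o(1)}),\qquad|\nabla\rho_2|\lesssim1 .
\]
By the Hessian condition, the extreme points for $\rho$ are within $O(\eps)$ of $x^0_\pm(t)$. At that distance, $\rho-\rho_0$ equals the constant $\eps^2\rho_2(t,x_\pm^0(t))$ up to $O(\lambda^C\eps^3)$. Compare with nearby level sets of $\rho_0$. This gives
\[
d-d_0=\eps^2\sum_\pm\frac{\rho_2}{|\nabla\rho_0|}(t,x^0_\pm(t))+O(\lambda^C\eps^3).
\]
Let $p_1(t)=x_+^0(t)-y$, and let $p_2,p_3,p_4$ be the other three points among $x^0_+(t)\pm y$ and $x^0_-(t)\pm y$. Then
\begin{equation}\label{wexp}
\eps^{-2}\lambda^4(d-d_0)(t)=\sum_{j=1}^4A_j(t)B\big(\lambda\rho_0(t,p_j(t))\big)+o(1).
\end{equation}
Here $A_j$ is the product of $4s_0/|\nabla\rho_0|$ at the relevant extreme point and $\rho_0\beta(\rho_0)|\nabla\rho_0|^{-4}$ at $p_j$.

The functions $A_j$ are nonnegative and uniformly Lipschitz, with upper bounds independent of $N_0$ and $K$. For small $r$, $A_1(0)$ has a positive lower bound, also independent of $N_0$ and $K$. Moreover, by \eqref{rhonear}, the derivative of $\rho_0(t,p_1(t))$ at $t=0$ is close to $q(0,x_1)\ne0$. Fix $N_0$ so that $N_0A_1(0)\ge1+\sum_{j>1}A_j(0)$.

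\smallskip\noindent{\bf The contradiction.}
Put $t=\varsigma/\lambda$. Along a subsequence, the right side of \eqref{wexp} converges for all $\varsigma\in\R$ to
\[
\Xi(\varsigma)=\sum_{j=1}^4\bar A_jB(\alpha_j+\nu_j\varsigma),\qquad\nu_1\ne0,\qquad N_0\bar A_1>\sum_{j>1}\bar A_j .
\]
Since $d$ is constant and $d_0\in S^0$, the $l$-th finite differences in $\varsigma$ of the left side are $O(\lambda^{2K+4-l+o(1)})$. Taking $l=2K+5$, we see that $\Xi$ is a polynomial. It is bounded, so it is constant.

The sum of the terms with $\nu_j\ne0$ is then constant and has mean zero. It therefore vanishes identically. But at $\varsigma=-\alpha_1/\nu_1$ it is at least $N_0\bar A_1-\sum_{j>1}\bar A_j>0$, a contradiction.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf The case $g\in\cG_0$.} Let $0\ne U\in\cK_M(g)$. By Proposition \ref{rigid} and \eqref{mass}, the integrable vector field $v\rho-2\im(\bar U\nabla U)$ is divergence free. Its integral is therefore zero, and
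\[
v(t)\int\rho=2\int\im(\bar U\nabla U).
\]
Mass and momentum are conserved, the latter because $W$ is even. So $v$ is constant. After a Galilean transformation we may assume that $\rho$ is independent of time. Then $U(t)=e^{-itH}U(0)$, where $H=-\Delta+W*\rho+f(\rho)$. The potential is integrable and smooth, and all its derivatives are bounded.

The orbit of $U$ is precompact in $L^2$, because it is bounded in $H^1$ and has fixed modulus. By the RAGE theorem, $U(0)$ belongs to the pure point subspace of $H$. There are no positive eigenvalues, so its spectral measure has compact support. By elliptic regularity, for each $x$ the function $t\mapsto U(t,x)$ is entire and of exponential type.

The identity $U(t,x)\overline{U(\bar t,x)}=\rho(x)$ extends to complex $t$. If $\rho(x)>0$, this function has no zeros. Hadamard's theorem then gives $U(t,x)=e^{i\omega(x)t}U(0,x)$ with $\omega(x)$ real. Averaging in time shows that the component of $U(0)$ in $\ker(H+\omega)$ is $1_{\{\omega(x)=\omega\}}U(0,x)$. If two components were nonzero, each would vanish on the open set where the other does not. This is excluded by unique continuation for $H$. Hence $U(t)=e^{i\omega t}U(0)$, and undoing the Galilean transformation gives \eqref{sol}.

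\smallskip\noindent{\bf Passage to $\cX$.}
Let $\cG$ be the set of all $g\in\cX$ for which the conclusion of the theorem holds. It contains $\cG_0$, so it is dense.

Let $\mathcal Z$ be the set of $U\in C(\R;L^2_{\rm loc})$ for which the distributions $\partial_tU,\partial_1U,\dots,\partial_nU,iU$ are linearly dependent over $\R$. This is a closed subset of a metrizable space. For nonzero $U\in\mathcal Z\cap L^\infty_tL^2_x$, the coefficient of $\partial_tU$ in such a relation cannot vanish, as the spatial Fourier transform shows. Hence the elements of $\mathcal Z\cap\cK_M(g)$ are exactly the solitary waves in $\cK_M(g)$. It follows that
\[
\cX\setminus\cG=\bigcup_{M,l\in\mathbb N}\{g:\ \operatorname{dist}(U,\mathcal Z)\ge1/l\text{ for some }U\in\cK_M(g)\}.
\]
Each set on the right is closed, by Lemma \ref{compact}(a). So $\cG$ is a $G_\delta$ set.
\end{proof}

\section{Proof of Theorem \ref{thm2} and examples}
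\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Extraction of the solitons.}
Let $R$ be a nonzero solitary wave \eqref{sol}, and let $\mathcal N=W*|Q|^2+f(|Q|^2)\in L^{n/2}$. Then $(-\Delta+\mathcal N)Q=-\omega Q$, so $\omega\ge0$. Hence $\|\nabla Q\|_2^2\le\|\mathcal N\|_{n/2}\|Q\|_{2^*}^2$, and Sobolev's inequality gives $\|\mathcal N\|_{n/2}\gtrsim1$. Since $\|\mathcal N\|_{n/2}\to0$ as $\|R(0)\|_{H^1}\to0$, we conclude that
\begin{equation}\label{gap}
\|R(0)\|_{H^1}\ge c(g)>0 .
\end{equation}

Let $t_k\to\infty$. By Lemma \ref{compact}(b) and Theorem \ref{thm1}, every weak limit of translates of $\psi(t_k)$ is the initial value of a solitary wave. Along a subsequence, the corresponding space-time translates of $\psi$ converge to that wave.

A bounded sequence in $H^1$ either tends to zero in $L^p$ for $2<p<2^*$, or has a subsequence of translates with a nonzero weak limit. Subtract such limits from $\psi(t_k)$ one after another. The centers diverge from each other, and the squares of the $H^1$ norms add asymptotically. By \eqref{gap}, the process stops after $J\le M^2/c(g)^2$ steps. Put
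\[
\psi_b(t)=\psi(t)-e^{it\Delta}\psi_+,\qquad S_k=\sum_{j=1}^JR_j(0,\cdot-x_{j,k}),\qquad r_k=\psi_b(t_k)-S_k .
\]
Then $r_k$ is bounded in $H^1$ and tends to zero in $L^p$. This proves \eqref{goal2} for $n=3,4$.

Now let $n\ge5$, and write $F=F_g(\psi)$. Since $\la S_k,r_k\ra_{H^1}\to0$, it suffices to show that $\la\psi_b(t_k),r_k\ra_{H^1}\to0$. For $T\ge1$,
\[
\psi_b(t_k)=i\int_0^Te^{-is\Delta}F(t_k+s)\,ds+\psi_{k,T},\qquad\psi_{k,T}:=e^{-iT\Delta}\psi_b(t_k+T).
\]

\smallskip\noindent{\bf Estimate for the integral.}
We have $|F|+|\nabla F|\le\sd\,(|\psi|+|\nabla\psi|)$, where $\sd=C\varpi(|\psi|^2)+|V|+|\nabla V|$ and $V=W*|\psi|^2$. The function $\sd$ is bounded in $L^\infty_tL^p_x$ for all $p$ near $n/2$. By Lemma \ref{cubes}, on $[t_k,t_k+T]$ it is the sum of two functions. The first is at most $\eta$ in $L^\infty_tL^{n/2}_x$. The second is bounded by $C(\eta,T)$ and supported in at most $C(\eta,T)$ cubes. The Strichartz bounds give
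\[
\int_0^T|\la F(t_k+s),e^{is\Delta}r_k\ra_{H^1}|\,ds\le C_T\eta+C(\eta,T)\sup_m\|e^{is\Delta}r_k\|_{L^2([0,T];H^1(\square_m))}.
\]
The supremum tends to zero as $k\to\infty$. For high frequencies this follows from local smoothing, and for low frequencies from $r_k\to0$ in $L^p$. So the left side tends to zero for each fixed $T$.

\smallskip\noindent{\bf Estimate for $\psi_{k,T}$.}
This function is bounded in $H^1$ and equals $i\int_T^\infty e^{-is\Delta}F(t_k+s)\,ds$. By \eqref{Fbound} and the dispersive estimate,
\[
\|e^{-is\Delta}\psi_{k,T}\|_{W^{1,p_0'}}\lesssim(T+s)^{1-\kappa_0}\qquad(s\ge0).
\]
Approximating each $R_j(0)$ by test functions, we get $\sup_k|\la\psi_{k,T},S_k\ra_{H^1}|\to0$ as $T\to\infty$. Next we use
\[
\psi_b(t_k)=e^{it_k\Delta}(\psi(0)-\psi_+)-i\int_0^{t_k}e^{is\Delta}F(t_k-s)\,ds .
\]
The product of $\psi_{k,T}$ with the first term tends to zero, because $e^{-it\Delta}\psi_b(t)\to0$ weakly. Its product with the second term is at most $C\int_0^\infty(T+s)^{1-\kappa_0}ds\lesssim T^{2-\kappa_0}$. Since $\kappa_0>2$, we obtain
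\[
\lim_{T\to\infty}\limsup_{k\to\infty}|\la\psi_{k,T},r_k\ra_{H^1}|=0 .
\]
Thus $r_k\to0$ in $H^1$, which is \eqref{goal2}. The sequence $t_k$ was arbitrary, and translates of solitary waves are solitary waves. So \eqref{goal} follows.
\end{proof}

\begin{example}[Saturated nonlinearities]\label{ex1}
Let $n\le5$ and $0<b<2/n$. By the conservation laws and the Gagliardo--Nirenberg inequality, every $H^1$ solution is global and bounded. So for $g\in\cG$, Theorem \ref{thm2} describes all finite energy solutions. The space $\mathcal F$ contains $f(s)=-\kappa s^c/(1+s^c)$ for $c>a$ and $\kappa>0$. Every equation near $(0,f)$ has solutions of negative energy. These cannot tend to zero in $L^p$ along any sequence of times, so $J\ge1$ for them.
\end{example}

\begin{example}[Pure powers]\label{ex2}
Let $2/n<a<c<b<2/(n-2)$. Then $(0,\pm s^c)\in\cX$. Hence Theorems \ref{thm1} and \ref{thm2} hold for a residual set of equations in every neighborhood of $i\partial_t\psi+\Delta\psi=\pm|\psi|^{2c}\psi$. This includes the focusing cubic equation in $\R^3$ and the focusing quadratic equation in $\R^5$.
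\end{example}

\section{Application}
Inelasticity of collisions has been proved for particular equations in particular regimes; see for instance \cite{MM}. For generic equations \eqref{SE}, Theorem \ref{thm1} gives it for all sizes, velocities and impact parameters.

\begin{proposition}
Let $g\in\cG$, and let $\psi$ be a solution on $\R$ which is bounded in $\cH$.
\begin{enumerate}
\item[(a)] If the orbit of $\psi$ is precompact in $L^2$ modulo translations, then $\psi$ is a solitary wave. In particular, there are no periodic, quasi-periodic or almost periodic breathers.
\item[(b)] Suppose that $\|\psi(t)-\sum_{j=1}^JR_j(t)\|_2\to0$ as $t\to-\infty$, where $J\ge2$ and the $R_j$ are nonzero solitary waves with distinct velocities. Then $\psi_+\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\phi$ be a Schwartz function. By dispersion, $\la q,e^{it\Delta}\phi\ra\to0$ as $|t|\to\infty$, uniformly over all translates $q$ of elements of a compact subset of $L^2$. So in case (a), $\psi$ is non-radiative, and Theorem \ref{thm1} applies.

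In case (b), the same observation gives $e^{-it\Delta}\psi(t)\to0$ weakly as $t\to-\infty$. If $\psi_+=0$, then $\psi$ is a single solitary wave. This is impossible, since it carries positive mass along two lines with different velocities.
\end{proof}

\section{Epilogue}
Three questions remain open.

The first concerns purely local equations, $W=0$. Our argument uses the convolution to compare the solution at two different points, and it needs perturbations of $W$ which are not radial. A new idea seems necessary for generic $f$ alone, and even more so for a given power.

The second is the convergence of the parameters. Theorem \ref{thm1} says that every limit of translates of a solution is one solitary wave. It does not rule out a slow drift within the set of solitary waves, for example through exchange of mass between distant solitons. For the non-radial energy-critical wave equation, Chen, Holmer and Shen \cite{CHS} have shown that resolution with fixed profiles can fail.

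The third is the convergence in $L^2$ for $n=3,4$. Rigidity holds in these dimensions, but we have not excluded a part of the solution which spreads slowly, carries mass, and is not a free wave. This is the zero frequency difficulty which also restricts \cite{T2007} and \cite{SW} to $n\ge5$.

\begin{thebibliography}{99}\small
\bibitem{BMW} B. Birnir, H. McKean and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{BJM} M. Borghese, R. Jenkins and K. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{CV} F. Cakoni and M. Vogelius, \emph{Singularities almost always scatter: regularity results for non-scattering inhomogeneities}, arXiv:2104.05058.
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
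\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{CKK} A. Comech, A. Komech and E. Kopylova, \emph{Attractors of Hamiltonian nonlinear partial differential equations}, arXiv:2212.14152.
\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Den} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).
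\bibitem{Enss} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering I}, Comm. Math. Phys. 61 (1978).
\bibitem{Fort} M. K. Fort, Jr., \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen 2 (1951).
\bibitem{FTY} J. Fr\"ohlich, T.-P. Tsai and H.-T. Yau, \emph{On the point-particle (Newtonian) limit of the non-linear Hartree equation}, Comm. Math. Phys. 225 (2002).
\bibitem{HJW} A. Hassell, Q. Jia and X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{IJ} A. Ionescu and D. Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. 13 (2003).
\bibitem{Jia} Q. Jia, \emph{Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data}, arXiv:2608.20072.
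\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KKO} K. Kim, S. Kwon and S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class}, Amer. J. Math. (2025).
\bibitem{KoT} H. Koch and D. Tataru, \emph{Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. 267 (2006).
\bibitem{KK} A. I. Komech and A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).
\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).
\bibitem{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.
\bibitem{MM} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. 183 (2011).
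\bibitem{Sig} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\bibitem{SW} A. Soffer and X. Wu, \emph{Soliton resolution for nonlinear Schr\"odinger type equations in the radial case}, arXiv:2304.04245.
\bibitem{T2004} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004).
\bibitem{T2007} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).
\end{thebibliography}

\end{document}
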